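\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[english]{babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcounter{paraga}[section]
\renewcommand{\theparaga}{{\bf\arabic{paraga}.}}
\newcommand{\paraga}{\medskip\addtocounter{paraga}{1}\noindent{\theparaga\ } }

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\eps{\varepsilon}
\def\les{\lesssim}
\def\cA{\mathcal A}
\def\cD{\mathcal D}
\def\cK{\mathcal K}
\def\cR{\mathcal R}
\def\cT{\mathcal T}
\def\cW{\mathcal W}
\def\cY{\mathcal Y}
\def\cZ{\mathcal Z}
\def\re{\mathrm{Re}\,}
\def\im{\mathrm{Im}\,}

\title{\LARGE{\textbf{Nekhoroshev estimates for Klein--Gordon oscillons in the energy space}}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Oscillons are localized, nearly periodic solutions of real Klein--Gordon equations, which are observed to survive for an extremely long time although no conserved charge protects them. We prove their existence and their orbital stability over exponentially long times, for weakly anharmonic equations in three space dimensions with a saturating analytic nonlinearity, and under arbitrary small perturbations in the energy space. This follows from a Nekhoroshev estimate for all solutions: in the non-relativistic limit, the mass and the energy of the limiting Schr\"odinger equation are adiabatic invariants for an exponentially long time. The proof combines periodic averaging in low regularity with dispersion.
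\end{abstract}

\section{Introduction}

We study the long-time behaviour of finite energy solutions of
\begin{equation*}
\begin{cases}
\partial_t^2\varphi-\Delta\varphi+\varphi=\eps^2f(\varphi)\\
f(\varphi)=O(\varphi^3),\quad 0<\eps\ll1
\end{cases}
\end{equation*}
where $\varphi$ is a real field on $\R\times\R^3$. When $f=0$, a lump of amplitude one and width $\eps^{-1}$ disperses after a time of order $\eps^{-2}$. We ask for how long the nonlinearity can hold it together.

\paraga Long-lived pulsating lumps were found numerically by Bogolyubskii and Makhankov (\cite{BM76}) and again by Gleiser (\cite{Gle94}). They are now called oscillons. They form spontaneously in cosmological models with potentials of the above type (\cite{AEF12}; see \cite{Fod19} for a review). For a complex field, the existence of stable lumps comes from the conservation of charge, but a real field has no charge. The accepted explanation, due to Kasuya, Kawasaki and Takahashi (\cite{KKT03}, see also \cite{MTY17}), is that the particle number is an adiabatic invariant. Formal asymptotics, going back to Segur and Kruskal (\cite{SK87}) in one dimension, predict that oscillons radiate at an exponentially small rate. The problem is to prove that they really are stable for an exponentially long time.

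\paraga Three kinds of rigorous results are close to this problem. In one dimension, there are special solutions which are localized up to exponentially small tails (\cite{GS01}, \cite{GGSZ25}); these results say nothing about nearby solutions. In higher dimension, the limit $\eps\to0$ is described by a nonlinear Schr\"odinger equation. For general finite energy data this is known on times of order $\eps^{-2}$ (\cite{MN02}), and longer times have been reached for solutions which disperse (\cite{Nak02}, \cite{Pas19}). Finally, estimates in the spirit of Nekhoroshev's theorem (\cite{Nek77}) hold for breathers on lattices (\cite{Bam96}) and for resonant wave equations on an interval (\cite{BN98}), where the linear frequencies are all close to integer multiples of a single one. For Gevrey solutions, exponential averaging is available as long as their Gevrey norm stays bounded (\cite{MS03}). None of this applies to oscillons: the continuous spectrum contains all their harmonics, and no bound on high norms is known.

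\paraga We will prove (Theorem~\ref{th1}) that, for all solutions with bounded data in the energy space, the mass $N$ and the energy $E$ of the limiting Schr\"odinger equation satisfy
\[ |N(t)-N(0)|\leq c_1\eps^2,\quad |E(t)-E(0)|\leq c_1\eps^b,\quad |t|\leq\exp(\eps^{-a}). \]
It follows (Theorem~\ref{th2}) that oscillons exist and are orbitally stable on this time scale. No symmetry, spatial decay or extra smoothness is required of the data. To our knowledge, stability was not known even for all polynomial times.

\paraga The strategy is that of Lochak (\cite{Loc92}), in the finitely differentiable form given to it by Bounemoura (\cite{Bou10}). Averaging along a \emph{periodic} flow meets no small divisors and makes sense in any norm invariant under that flow. It yields one almost conserved quantity, with an accuracy set by the number of derivatives one can spend. Conservation of energy and convexity then confine the solution. Here the periodic flow is the oscillation at the mass frequency, and the role of convexity is played by the coercivity of $E$ at fixed $N$.

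The difficulty is that a finite energy solution has only one derivative to spend. Our main point is that dispersion supplies the others: the solution is the sum of a Gevrey function and of a remainder which is square integrable in time, and this remainder affects the adiabatic invariant only at second order. The idea that the non-radiating part of a solution is smoother than the data comes from Tao (\cite{Tao07}). We also borrow the use of light cones from Morawetz and Strauss (\cite{MS72}), and averaging by finite differences of stroboscopic samples from Gelfreich and Vieiro (\cite{GV18}).

\section{Main result}

\paraga We assume that, for some $\varrho>0$,
\begin{equation}\label{A}\tag{A}
\begin{cases}
f \text{ is holomorphic on } \{|\im z|<2\varrho\} \text{ and real on }\R,\\
f' \text{ is bounded on this strip},\quad f(0)=f'(0)=f''(0)=0.
\end{cases}
\end{equation}
Examples are $u-\sin u$ and $u-u(1+u^2)^{-p}$ with $p>0$. Let $V$ be the primitive of $f$ with $V(0)=0$. Setting $\varphi(t,x)=u(\eps^2t,\eps x)$, the equation becomes
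\begin{equation}\label{KG}\tag{$\ast$}
Lu:=\eps^2\partial_t^2u-\Delta u+\eps^{-2}u=f(u).
\end{equation}
This is the Klein--Gordon equation with speed of light $\eps^{-1}$, and we use these variables from now on. We write
\[ \dot u=\eps^2\partial_tu,\quad \Lambda=(1-\eps^2\Delta)^{1/2},\quad \omega=\eps^{-2}\Lambda,\quad \psi=u+i\Lambda^{-1}\dot u, \]
so that (\ref{KG}) reads $i\partial_t\psi=\omega\psi-\Lambda^{-1}f(\re\psi)$. The nonlinear term is Lipschitz on $H^1(\R^3,\C)$, so there is a global continuous flow on this space, which also preserves $H^2$. It conserves the energy
\begin{equation}\label{energy}
H=\eps^{-2}N(\psi)+\int\Big(\tfrac12|\nabla\psi|^2-V(\re\psi)\Big)dx,\quad N(\psi)=\tfrac12\int|\psi|^2dx.
\end{equation}
The first term generates the flow $\psi\mapsto e^{-it/\eps^2}\psi$, of period
\[ h=2\pi\eps^2. \]
The energy of the averaged equation is
\[ E(\psi)=\int\Big(\tfrac14|\nabla\psi|^2-[V](\psi)\Big)dx,\quad [V](z)=\frac1{2\pi}\int_0^{2\pi}V(\re e^{-i\theta}z)\,d\theta. \]

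\paraga We can now state the Nekhoroshev estimate.

\begin{theorem}\label{th1}
There are absolute constants $a,b>0$ with the following property. Let $f$ satisfy~(\ref{A}) and let $R>0$. Then there exist $\eps_0$ and $c_1$ such that, for $\eps\leq\eps_0$, every solution of~(\ref{KG}) with $\|\psi(0)\|_{H^1}\leq R$ satisfies
\[ |N(\psi(t))-N(\psi(0))|\leq c_1\eps^2,\quad |E(\psi(t))-E(\psi(0))|\leq c_1\eps^b \]
for $|t|\leq\exp(\eps^{-a})$.
\end{theorem}

Our exponent $a$ is small, whereas formal asymptotics suggest a lifetime of order $\exp(c/\eps)$; we do not reach this value. The proof uses the boundedness of $f'$ and the integrable decay of linear waves in $\R^3$. It therefore covers neither polynomial nonlinearities nor the one-dimensional problem of~\cite{SK87}.

\paraga For $n>0$, let $\mathcal E(n)$ be the infimum of $E$ on $\{N=n\}\subset H^1$, and let $\Sigma_n$ be the set of minimizers. If $V\geq0$ and $V\not\equiv0$, as in the examples above, a dilation shows that $\mathcal E(n)<0$ for all large $n$.

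\begin{theorem}\label{th2}
Let $f$ satisfy~(\ref{A}).

(i) Given $R,e>0$, there exist $\eps_0,c_2>0$ such that if $\eps\leq\eps_0$, $\|\psi(0)\|_{H^1}\leq R$ and $E(\psi(0))\leq-e$, then
\[ \sup_{x_0\in\R^3}\int_{|x-x_0|\leq1}|\psi(t,x)|^2dx\geq c_2,\quad |t|\leq\exp(\eps^{-a}). \]

(ii) If $\mathcal E(n)<0$, then $\Sigma_n$ is non-empty and compact up to translations. For every $\eta>0$ there exist $\eta',\eps_0>0$ such that, if $\eps\leq\eps_0$ and $d_{H^1}(\psi(0),\Sigma_n)\leq\eta'$, then
\[ d_{H^1}(\psi(t),\Sigma_n)\leq\eta,\quad |t|\leq\exp(\eps^{-a}). \]
\end{theorem}

The solutions in (ii) are the oscillons. The size $\eta'$ of the allowed perturbations does not depend on $\eps$.

\paraga We write $A\les B$ when $A\leq CB$ for a constant $C$ depending only on $f$ and $R$, and $\eps$ is always assumed small in terms of $f$ and $R$. Section~\ref{s3} contains the splitting of a solution and the averaging. The two theorems are proved in Section~\ref{s4}.

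\section{Analytical part}\label{s3}

We first collect some estimates in~\ref{ss1} and study the linear equation in~\ref{ss2}. In~\ref{ss3} we split a solution into a smooth part and a dispersive part, and in~\ref{ss4} we carry out the averaging.

\subsection{Elementary estimates}\label{ss1}

\paraga Put $z^\flat=\min(1,|z|)$. By (\ref{A}) and Cauchy's estimates, for $|\im z|\leq\varrho$,
\[ |f(z)|\les(z^\flat)^2|z|,\quad|f'(z)|\les(z^\flat)^2,\quad|f''(z)|\les z^\flat,\quad|f'''(z)|+|f''''(z)|\les1. \]
We denote by $\|\cdot\|_p$ the norm of $L^p(\R^3)$, by $L^rB$ the space $L^r(\R_t,B)$, and by $\|\cdot\|_{2,2}$ the norm of $L^2L^2$. We will use the spaces on $\R^3$
\[ Y=L^4+L^8,\quad Y'=L^{4/3}\cap L^{8/7},\quad Z=L^4\cap L^{8/3}. \]
Then $H^1\subset Z$, $L^2\cap Y\subset Z$, and $\|q^\flat\|_Z\les\|q\|_2^{1/2}$ when $\|q\|_2\les1$. H\"older's inequality, and the Gagliardo--Nirenberg inequality on unit cubes, give
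\begin{gather}
\|qg\|_2\les\|q\|_Z\|g\|_Y,\quad\|qg\|_{Y'}\les\|q\|_Z\|g\|_2,\label{holder}\\
\|g\|_\infty\les\|g\|_Y+\|g\|_Y^{1/4}\|\nabla g\|_Y^{3/4}.\label{GN}
\end{gather}

Fix a smooth even function $0\leq\chi\leq1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $\mu\geq1$, let $P_\mu$ be the Fourier multiplier $\chi(|\xi|/\mu)$ and $Q_\mu=1-P_\mu$. We set $P=P_{1/\eps}$ and $Q=Q_{1/\eps}$. Then $\|Q_\mu g\|_Z\les\mu^{-1/4}\|g\|_{H^1}$.

All our norms are translation invariant, and convolution with a finite measure is bounded for them. In particular $\|Q_\mu g\|\les\mu^{-1}\|\nabla g\|$. We call $g$ \emph{band-limited} if its spatial spectrum lies in $|\xi|\leq2/\eps$. On such functions, $\eps\nabla$ and the powers of $\Lambda$ are convolutions with measures of bounded mass. Since $\eps^4\partial_t^2g=\eps^2Lg-\Lambda^2g$, Taylor's formula on a time interval of length $\eps^2$ gives, in any of these norms,
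\begin{equation}\label{dot}
\|\dot g\|\les\|g\|+\eps^2\|Lg\|,\quad g\text{ band-limited}.
\end{equation}

\paraga Let $U(t)=e^{-it\omega}$. We need two classical facts about the Klein--Gordon equation in $\R^3$, which we state after rescaling. The first is the dispersive estimate (\cite{Bre85}, \cite{GV85}): $U(t)\Lambda^{-s}$ maps $L^{p'}$ to $L^p$ with norm $O(|t|^{-3(1/2-1/p)})$ for $p\geq2$ and $s>5(1/2-1/p)$, uniformly in $\eps$. Thus
\begin{equation}\label{disp}
\|U(t)\Lambda^{-2}g\|_p\les|t|^{-3(1/2-1/p)}\|g\|_{p'},\quad2\leq p\leq8.
\end{equation}
The norm of $U(t)\Lambda^{-2}$ from $Y'$ to $Y$ is therefore $\les\min(|t|^{-3/4},|t|^{-9/8})$, which is integrable. By the $TT^*$ argument,
\begin{equation}\label{stri}
\|U(t)\Lambda^{-1}\phi\|_{L^2Y}\les\|\phi\|_2.
\end{equation}
The retarded inverse of $L$ is
\[ GF(t)=\int_{-\infty}^t\sin((t-s)\omega)\Lambda^{-1}F(s)\,ds. \]
It follows that $PG$ is bounded from $L^rY'$ to $L^rY$ for $r=2,\infty$, and from $L^2Y'$ to $L^\infty L^2$.

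The second fact is the formula for the kernel of $G$ (see \cite{MS72}). With $\rho=(s^2-\eps^2|x|^2)^{1/2}$ and $J_1$ the Bessel function,
\begin{equation}\label{kernel}
G(s,x)=\frac{\delta(s-\eps|x|)}{4\pi|x|}-\frac{J_1(\rho/\eps^2)}{4\pi\eps\rho}\,\mathbf 1_{s>\eps|x|}.
\end{equation}
As $|J_1(z)|\les z^{-1/2}$, the last term is $\les s^{-3/4}(s-\eps|x|)^{-3/4}$.

If $q$ is real and $Lq=F$, then $\phi=q+i\Lambda^{-1}\dot q$ solves $i\partial_t\phi=\omega\phi-\Lambda^{-1}F$. We say that $q$ is \emph{bounded in energy} if $\|\phi\|_{L^\infty H^1}+\|F\|_{L^\infty L^2}\les1$. In this case, since $\Lambda-1\leq\eps|\xi|$,
\begin{equation}\label{near}
\|\phi(t+s)-e^{-is/\eps^2}\phi(t)\|_2\les|s|/\eps.
\end{equation}

\paraga We now introduce averages over many periods. Let $\Gamma=h\Z\times\R^3$, with the measure $d\gamma$ equal to $h$ times the counting measure times Lebesgue measure. Let $\tau_\gamma g=g(\cdot+\gamma)$, and write $\tau_s$ for a shift in time only. For $1\leq\mu\leq\eps^{-2}/8$, put
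\[ \cA_\mu=\sum_{k\in\Z}a_k\tau_{kh},\quad a_k=h\mu\,\check\chi(\mu kh),\quad S_\mu=\cA_\mu P_\mu, \]
where $\check\chi$ is the inverse Fourier transform of $\chi$. By Poisson's formula, $\cA_\mu$ multiplies the time frequency $\nu$ by $\sum_j\chi((\nu-j\eps^{-2})/\mu)$. In particular $S_{\mu'}S_\mu=S_\mu$ for $\mu'\geq2\mu$. The kernel $K_\mu$ of $S_\mu$ is an entire function on $\C^4$, and
\begin{equation}\label{Kmu}
|K_\mu(\zeta)|\les\mu^4(1+\mu|\re\zeta|)^{-6}e^{4\mu|\im\zeta|},\quad\int_\Gamma K_\mu(\gamma-\zeta)\,d\gamma=1.
\end{equation}
We set $S_\mu^\zeta g=\int_\Gamma K_\mu(\gamma-\zeta)\tau_\gamma g\,d\gamma$. This is entire in $\zeta$, and $S_\mu^{\zeta+\gamma}=\tau_\gamma S_\mu^\zeta$ for $\gamma\in\Gamma$.

\begin{lemma}\label{bern}
Let $\Phi$ be a holomorphic map from $\{\zeta\in\C^4:|\im\zeta|<\sigma\}$ to the unit ball of $L^\infty Y$ or of $L^\infty L^2$, such that $\Phi(\gamma)=\tau_\gamma\Phi(0)$ for $\gamma\in\Gamma$. Then, for an absolute constant $C_0$,
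\[ \|(1-S_\mu)\Phi(0)\|+\|Q_{2\mu}\Phi(0)\|\leq C_0e^{-\sigma\mu/C_0}. \]
\end{lemma}

\begin{proof}
We have $(1-S_\mu)\Phi(0)=\Phi(0)-\int_\Gamma K_\mu\Phi\,d\gamma$. By Poisson's formula, the right-hand side vanishes if $\Phi$ is replaced by a bounded function on $\R^4$ with spectrum in the ball of radius $\mu/2$. By Bernstein's approximation theorem, $\Phi$ is uniformly within $Ce^{-\sigma\mu/C}$ of such a function. Finally $Q_{2\mu}=Q_{2\mu}(1-S_\mu)$.
\end{proof}

\subsection{The linear case}\label{ss2}

Nonlinear terms will be treated as potentials, and the next norm describes which potentials let fast waves escape. Put $\kappa=1/288$. For a function $q$ on $\R\times\R^3$, let $\|q\|_\cW$ be the smallest $C$ such that
\begin{itemize}
\item[(W1)] $\|q\|_{L^\infty L^2}\leq C$;
\item[(W2)] $\int|q(t_0\pm\eps|x-x_0|,x)|^2dx\leq C^2$ for almost every $(t_0,x_0)$;
\item[(W3)] $\|q\,U(t)\Lambda^{-1}Q_\lambda\phi\|_{2,2}\leq C\lambda^{-\kappa}\|\phi\|_2$ for all $\phi\in L^2$ and $1\leq\lambda\leq1/\eps$.
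\end{itemize}
This norm is translation invariant and monotone in $|q|$.

\begin{lemma}\label{weights}
Let $q$ be bounded in energy, with $(q,\partial_tq)$ continuous in time with values in $H^2\times H^1$. Assume that either $\|\dot q\,Lq\|_{L^1L^1}\les1$, or $Lq=\mathbf 1_{[0,T]}f(q)$ for some $T$. Then $\|q\|_\cW\les1$.
\end{lemma}

\begin{proof}
Property (W1) is clear. The density $e=\frac12(\dot q^2+\eps^2|\nabla q|^2+q^2)$ satisfies
\[ \partial_te=\mathrm{div}(\dot q\nabla q)+\dot q\,Lq,\quad\int e\,dx\les1. \]
Its flux through the cone $t=t_0\pm\eps|x-x_0|$ is $e\pm\eps\dot q\,\partial_rq\geq q^2/2$, where $r=|x-x_0|$. Integrating inside the cone gives (W2) in the first case. In the second case we treat $t<0$, $0\leq t\leq T$ and $t>T$ separately. On $[0,T]$ we use the conserved density $e-\eps^2V(q)$, whose flux is at least $q^2/4$.

For (W3), we use the local smoothing estimate: for every unit cube $\square$,
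\begin{equation}\label{kato}
\int_\R\int_\square|U(t)Q_\lambda\phi|^2dx\,dt\les\lambda^{-1}\|\phi\|_2^2.
\end{equation}
To see this, split $\hat\phi$ into six sectors where $\pm\xi_j\geq|\xi|/\sqrt3$. There $|\partial_{\xi_j}\omega|=|\xi_j|/\Lambda\gtrsim\lambda$ for $|\xi|\geq\lambda$. For fixed $x_j$, take $\omega$ as a new variable in place of $\xi_j$ and apply Plancherel's theorem.

Let $I$ be a unit time interval and $g=e^{it/\eps^2}P_\mu(q+i\Lambda^{-1}\dot q)$. Since $0\leq\omega-\eps^{-2}\leq|\xi|^2/2$, the equation gives $\|g\|_{H^2}+\|\partial_tg\|_{H^2}\les\mu^3$. By Sobolev's inequality, summing over a tiling of $\R^3$,
\[ \sum_\square\sup_{I\times\square}|g|^2\les\mu^6. \]
Now $|q|\leq|g|+|Q_\mu q|$. We use (\ref{kato}) for the first term, and (\ref{holder}) and (\ref{stri}) for the second. With $\mu=\lambda^{1/8}$,
\[ \|q\,U(t)\Lambda^{-1}Q_\lambda\phi\|_{L^2(I\times\R^3)}\les(\mu^3\lambda^{-1/2}+\mu^{-1/4})\|\phi\|_2\les\lambda^{-1/32}\|\phi\|_2. \]
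Let $\mathsf T$ be the operator in (W3). By this estimate and (\ref{disp}), the block of $\mathsf T\mathsf T^*$ between $[n,n+1]$ and $[n',n'+1]$ has norm $\les\min(\lambda^{-1/16},|n-n'|^{-9/8})$. The sum over $n'$ is $\les\lambda^{-1/144}$, which proves (W3).
\end{proof}

We call \emph{weight} a function $0\leq\beta\leq1$ with $\|\beta\|_\cW\leq1$, and we define
\[ \|g\|_X=\sup_\beta\|\beta g\|_{2,2},\quad\|F\|_{X'}=\inf\{\|g\|_{2,2}:F=\beta g,\ \beta\text{ a weight}\}. \]
The squares of weights form a convex, translation invariant set. By the Cauchy--Schwarz inequality, convolutions with finite measures are thus bounded on $X'$, as they are on $X$. We have $|\iint Fg|\leq\|F\|_{X'}\|g\|_X$ and $\|g\|_X\les\|g\|_{L^2Y}$. The dual form of (W3) is
\begin{equation}\label{dual}
\Big\|\int U(-s)\Lambda^{-1}Q_\lambda F(s)\,ds\Big\|_2\leq\lambda^{-\kappa}\|F\|_{X'}.
\end{equation}
Below, $G_n$ denotes the part of $G$ with $n\leq t-s<n+1$.

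\begin{proposition}\label{linhigh}
We have $\|GQF\|_X\les\eps^{\kappa/3}\|F\|_{X'}$ and $\|GF\|_X\les\|F\|_{L^1L^2}$.
\end{proposition}

\begin{proof}
The second estimate follows from (\ref{stri}) and Minkowski's inequality. For the first, (\ref{dual}) gives $\|G_nQF\|_{2,2}\les\eps^\kappa\|F\|_{X'}$ for every $n$.

For an integer $S\geq1$, let $\mathsf G$ be convolution with the absolute value of the kernel (\ref{kernel}), restricted to $s\geq S$. Slice this kernel along the cones $s-\eps|x|=\sigma$. By (W2), for any weight $\beta$,
\[ \|\mathsf G\beta^2\|_{L^\infty}+\|\mathsf G^*\beta^2\|_{L^\infty}\les\frac\eps S+\int_0^\infty\sigma^{-3/4}\max(\sigma,S)^{-3/4}d\sigma\les S^{-1/2}. \]
Since $|\mathsf G(\beta g)|^2\leq\mathsf G(\beta^2)\,\mathsf G(|g|^2)$, the norm of $\mathsf G$ from $X'$ to $X$ is $\les S^{-1/2}$. So $GQ$ has norm $\les S\eps^\kappa+S^{-1/2}$, and we take $S$ of order $\eps^{-2\kappa/3}$.
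\end{proof}

For $\lambda\geq1$ fixed and $\eps$ small, we now set
\[ \Pi=\cA_{2\lambda^2}P_\lambda,\quad\cK=(P-\Pi)G,\quad\|g\|_*=\|g\|_{L^2Y}+\|g\|_{L^\infty L^2}. \]
The operator $\cA_{2\lambda^2}$ is the identity on free waves with $|\xi|\leq2\lambda$, because their frequencies $\pm\omega$ are within $2\lambda^2$ of $\pm\eps^{-2}$.

\begin{proposition}\label{linlow}
Let $\beta$ be a weight and $|F|\leq(\beta+q^\flat)|g|$. Set $\eta=\lambda^{-\kappa/54}+\|q^\flat\|_{L^\infty Z}$. Then, with constants independent of $\lambda$,
\[ \|\cK F\|_*\les\eta\|g\|_{2,2},\quad\|\cK F\|_{L^\infty Y}\les\eta\|g\|_{L^\infty L^2}. \]
\end{proposition}

\begin{proof}
The contribution of $q^\flat$ is bounded by (\ref{holder}) and the mapping properties of $PG$. So we may assume $F=\beta g$. Let $r=2$ or $\infty$, and write
\[ \cK=PQ_\lambda G+(1-\cA_{2\lambda^2})P_\lambda G. \]

By (\ref{dual}), $PQ_\lambda G_nF$ is $\les\lambda^{-\kappa}\|g\|_{L^rL^2}$ in $L^rL^2$. By (\ref{disp}), it is $\les\|g\|_{L^rL^2}$ in $L^rL^5$, and $\les n^{-9/8}\|g\|_{L^rL^2}$ in $L^rL^8$ for $n\geq1$. Interpolating the first two bounds gives the factor $\lambda^{-\kappa/6}$ in $L^rL^4$. Hence
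\[ \|PQ_\lambda GF\|_{L^rY}\les\sum_{n\geq0}\min\big(\lambda^{-\kappa/6},(1+n)^{-9/8}\big)\|g\|_{L^rL^2}\les\lambda^{-\kappa/54}\|g\|_{L^rL^2}. \]
The bound in $L^\infty L^2$ for $r=2$ is (\ref{dual}) itself.

Since $\cA_{2\lambda^2}$ fixes the relevant free waves, the second part of $\cK$ is
\[ -\sum_ka_k\int_t^{t+kh}\sin((t+kh-s)\omega)\Lambda^{-1}P_\lambda F(s)\,ds. \]
By (\ref{disp}) with $p=4$, its norm from $L^rY'$ to $L^rY$ is $\les\sum|a_k||kh|^{1/4}\les\lambda^{-1/2}$. Its norm from $L^2L^2$ to $L^\infty L^2$ is $\les\sum|a_k||kh|^{1/2}\les\lambda^{-1}$.
\end{proof}

\subsection{Splitting of a solution}\label{ss3}

\paraga We return to (\ref{KG}), with $\psi(0)\in H^2$ and $\|\psi(0)\|_{H^1}\leq R$. Since $|[V](z)|\les|z|^2$, there is $M=M(f,R)$ such that $\|\psi\|_{H^1}\leq M/2$ whenever $N(\psi)\leq N(\psi(0))+1$ and $E(\psi)\leq E(\psi(0))+1$. Put
\[ \bar u=Pu,\quad y=Qu,\quad\beta_0=u^\flat+\bar u^\flat. \]
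In the rest of this section we assume that, for some $0<T\leq\exp(\eps^{-a})$,
\begin{equation}\label{H}\tag{H}
\sup_{[0,T]}\|\psi(t)\|_{H^1}\leq M,\quad\|\beta_0y\|_{L^2([0,T]\times\R^3)}\leq\eps.
\end{equation}
The exponent $a$ is chosen after Proposition~\ref{gevrey}, and plays no role before. Outside $[0,T]$ we replace $u$ by its free evolution, so that on $\R\times\R^3$
\[ u=u^0+GF,\quad u^0=\re U(t)\psi(0),\quad F=\mathbf 1_{[0,T]}f(u). \]
By Lemma~\ref{weights}, $\|u\|_\cW\les1$. Also $\|y\|_{L^\infty L^2}\les\eps$ and $\|y\|_{L^\infty Z}\les\eps^{1/4}$.

Given $0<\delta<1$, we say that $q$ is \emph{small} if $\|q^\flat\|_{L^\infty Z}\leq\delta$. By Proposition~\ref{linlow} and (\ref{holder}),
\begin{equation}\label{contr}
\begin{gathered}
\text{if }q\text{ is small and }|W|\les(u^\flat+q^\flat)^2,\text{ then}\\
\|\cK(Wg)\|_*\leq\tfrac12\|g\|_{L^2Y},\quad\|\cK(Wg)\|_{L^\infty Y}\leq\tfrac12\|g\|_{L^\infty Y},
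\end{gathered}
\end{equation}
provided $\delta$ and $1/\lambda$ are small enough. In each use of (\ref{contr}), the constant in the bound on $W$ depends only on $f$. We fix $\delta$, then $\lambda$, in the first two steps of the next proof. Both depend only on $f$ and $R$, and afterwards implicit constants may depend on them.

\begin{proposition}[Splitting]\label{split}
We have $u=v+w+y$, where $v$ and $w$ are real and band-limited, and
\begin{equation}\label{eqv}
v=\Pi u+\cK f(v),\quad\|(v-u)^\flat\|_{L^\infty Z}\leq\delta/4.
\end{equation}
Moreover:

(i) $w$, $\dot w$, $\nabla w$, $\nabla\dot w$ and $\eps^{-1}(\tau_hw-w)$ are $\les1$ in the norm $\|\cdot\|_*$, and $\|w\|_\cW\les1$;

(ii) $v$ and $\dot v$ are $\les1$ in $L^\infty H^1$, in $L^\infty L^\infty$ and in $\cW$;

(iii) $\|\nabla v\|_{L^\infty Y}\les1$, $\|\tau_hv-v\|_{L^\infty Y}\les h$ and $\|\tau_hv-v\|_{L^\infty L^2}\les\eps$.
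\end{proposition}

By (\ref{GN}), (i) also shows that $w$ and $\dot w$ are $\les1$ in $L^2L^\infty$.

\begin{proof}
{\it First step.} Let $w^0=(P-\Pi)u^0=PQ_\lambda u^0$. By (\ref{stri}), $\|w^0\|_*\les\lambda^{-1}$ and $\|\nabla w^0\|_*\les1$. We solve
\begin{equation}\label{eqw}
w=w^0+\cK\big(F-f(\bar u-w)\big)=w^0+\cK(F_1+F_2+F_3),
\end{equation}
where
\[ F_1=\mathbf 1_{[0,T]}(f(u)-f(\bar u)),\quad F_2=-\mathbf 1_{\R\setminus[0,T]}f(\bar u),\quad F_3=f(\bar u)-f(\bar u-w). \]
By (\ref{H}), $|F_1|\leq\beta_0g_1$ with $\|g_1\|_{2,2}\les\eps$. Outside $[0,T]$, $\bar u$ is a free wave, so (\ref{stri}) gives $|F_2|+|\nabla F_2|\leq\beta_0g_2$ with $\|g_2\|_{2,2}\les1$. Since $\beta_0\leq2u^\flat+y^\flat$, Proposition~\ref{linlow} yields
\[ \|w^0+\cK(F_1+F_2)\|_*\les\lambda^{-\kappa/54}+\eps^{1/4}. \]
This is less than $\delta^4/2$ for $\lambda$ large.

On the ball $\|w\|_*\leq\delta^4$ we have $\|w^\flat\|_{L^\infty Z}\les\delta^2$. By (\ref{contr}), $w\mapsto\cK F_3$ is $\frac12$-Lipschitz there, and it vanishes at $0$. So (\ref{eqw}) has a real band-limited solution in this ball. The function $v=\bar u-w$ satisfies (\ref{eqv}), because $\bar u=Pu^0+PGF$ and $u-v=w+y$.

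\medskip
{\it Second step.} The norm $\|\nabla w\|_*$ is finite, since $w$ is band-limited. We have $\|\nabla\cK F_1\|_*\les\eps^{-1}\|\cK F_1\|_*\les1$ and $\|\cK\nabla F_2\|_*\les1$. With $\beta_1=\bar u^\flat+w^\flat$,
\[ |\nabla F_3|=|f'(v)\nabla w+(f'(\bar u)-f'(v))\nabla\bar u|\les\beta_1\big(\beta_1|\nabla w|+|w||\nabla\bar u|\big). \]
By (\ref{holder}) and (\ref{GN}), the bracket is $\les\|w\|_*+\|\nabla w\|_*$ in $L^2L^2$. By Proposition~\ref{linlow}, this term can be absorbed when $\delta$ and $1/\lambda$ are small enough. Hence $\|\nabla w\|_*\les1$.

Next, $Lw=(P-\Pi)(F_1+F_2+F_3)$ is $\les1$ in $L^2Y'$, in $L^2L^2$ and in $L^\infty L^2$. By Bernstein's inequality,
\[ \|Lw\|_*+\eps\|\nabla Lw\|_*\les\eps^{-3/4}. \]
So (\ref{dot}) gives the bounds on $\dot w$ and $\nabla\dot w$. In particular $w$ is bounded in energy and $\|\dot w\,Lw\|_{L^1L^1}\les1$, and Lemma~\ref{weights} gives $\|w\|_\cW\les1$.

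The symbol $e^{-2\pi i\Lambda}-1$ of $U(h)-1$ is a smooth function of $\eps\xi$ which vanishes at $0$. Hence $\|(U(h)-1)g\|\les\eps\|\nabla g\|$ for band-limited $g$. Duhamel's formula over one period now gives $\|\tau_hw-w\|_*\les\eps+h\eps^{-3/4}\les\eps$. This proves (i).

\medskip
{\it Third step.} As $v=\bar u-w$, it is $\les1$ in $L^\infty H^1$ and in $\cW$. By (\ref{near}) and (i), $\|\tau_hv-v\|_{L^\infty L^2}\les\eps$. The operator $\cK$ commutes with translations, so
\[ \nabla v=\nabla\Pi u+\cK(f'(v)\nabla v),\quad\tau_hv-v=(\tau_h-1)\Pi u+\cK\big(f(\tau_hv)-f(v)\big). \]
Here $\|\nabla\Pi u\|_{L^\infty Y}\les1$, and $\|(\tau_h-1)\Pi u\|_{L^\infty Y}\les h$ because $\Pi$ has a smooth kernel. The function $|v-u|+|\tau_hv-u|$ is small, by (\ref{eqv}) and (\ref{near}). So (\ref{contr}) gives (iii), and $v$ is bounded by (\ref{GN}).

Finally, $Lv=\Pi F+(P-\Pi)f(v)$ is $\les1$ in $L^\infty L^2$, in $L^\infty L^\infty$ and in $\cW$. The bounds on $\dot v$ follow from (\ref{dot}).
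\end{proof}

\paraga Equation (\ref{eqv}) contains no initial data, and its source $\Pi u$ is an entire function of the shift $\gamma$. We use this to show that $v$ is exponentially close to an analytic function of $\gamma$, by a Newton scheme with analytic smoothing in the manner of Moser and Zehnder (\cite{Zeh75}). Put $\cY=L^\infty Y$ and $\cZ=L^\infty(L^{8/3}\cap L^\infty)$.

\begin{proposition}\label{gevrey}
There are an absolute constant $0<\alpha<1/4$ and a holomorphic map $\Phi:\{|\im\zeta|<\eps^{1/2}\}\to\cZ$ such that $\|\Phi\|_\cZ\les1$, $|\im\Phi|\leq\varrho/2$, $\Phi(\gamma)=\tau_\gamma\Phi(0)$ for $\gamma\in\Gamma$, and
\[ \|v-\Phi(0)\|_\cZ\leq\exp(-\eps^{-\alpha}). \]
\end{proposition}

\begin{proof}
Let $g$ be the convolution of $v$ with a measure of bounded mass. Then $\|g\|_{L^\infty L^2}+\|\nabla g\|_\cY\les1$. By (\ref{GN}) and $\|g\|_{8/3}\leq\|g\|_2^{3/4}\|g\|_\infty^{1/4}$,
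\begin{equation}\label{interp}
\|g\|_\cZ\les\|g\|_\cY^{1/16}.
\end{equation}
By Proposition~\ref{split}(iii), $\|\tau_\gamma v-v\|_\cY\les|\gamma|$ on $\Gamma$, and so $\|\tau_\gamma v-v\|_\cZ\les|\gamma|^{1/16}$.

Let $C_*=400C_0$, where $C_0\geq1$ comes from Lemma~\ref{bern}. For a large constant $\mu_0$ depending on $f$ and $R$, define
\[ \mu_j=\mu_0C_*^j,\quad d_0=\mu_0^{-1/2},\quad d_{j+1}=d_j^{33/32},\quad\sigma_j=\frac{\log(1/d_j)}{200\mu_j}. \]
The sequence $\sigma_j$ is decreasing. Let $J$ be the last index with $\mu_J\leq\eps^{-1/2}$, and let $v_j=S_{\mu_j}v$. We claim that
\begin{equation}\label{claim}
\|v-v_j\|_\cY\leq d_j,\quad0\leq j\leq J.
\end{equation}
This holds for $j=0$, since $\|v-v_0\|_\cY\les\mu_0^{-1}$. Assume that it holds up to some $j\leq J$.

Since $v_i-v_{i-1}=S_{\mu_i}(v-v_{i-1})$, the entire function
\[ \Phi_j(\zeta)=S_{\mu_0}^\zeta v+\sum_{i=1}^jS_{\mu_i}^\zeta(v-v_{i-1}) \]
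satisfies $\Phi_j(0)=v_j$ and $\Phi_j(\zeta+\gamma)=\tau_\gamma\Phi_j(\zeta)$. Let $|\im\zeta|<\sigma_j$ and $|\re\zeta|\leq h$. By (\ref{Kmu}) and (\ref{interp}), the $i$-th term of the sum is
\[ \les e^{4\mu_i\sigma_i}d_{i-1}^{1/16}\leq d_{i-1}^{1/32} \]
in $\cZ$. Moreover $S_{\mu_0}^\zeta v-v=\int_\Gamma K_{\mu_0}(\gamma-\zeta)(\tau_\gamma v-v)\,d\gamma$ is $\les e^{4\mu_0\sigma_0}\mu_0^{-1/16}\leq d_0^{1/32}$. Therefore
\begin{equation}\label{close}
\|\Phi_j(\zeta)-v\|_\cZ\les d_0^{1/32}.
\end{equation}

For $\mu_0$ large, it follows that $|\im\Phi_j|\leq\varrho/2$ and that $\Phi_j(\zeta)-u$ is small. Let $W(\zeta)$ be multiplication by $f'(\Phi_j(\zeta))$. By (\ref{contr}), $\cK W(\zeta)$ has norm at most $\frac12$ on $\cY$. Translating by $\Gamma$, the same is true on the whole tube $|\im\zeta|<\sigma_j$. On this tube we can thus define
\[ \Psi(\zeta)=(1-\cK W(\zeta))^{-1}\Big(S_{4\lambda^2}^\zeta\Pi u+\cK\big(f(\Phi_j(\zeta))-W(\zeta)\Phi_j(\zeta)\big)\Big). \]
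This map is holomorphic with values in $\cY$, and it is bounded independently of $j$ and $\mu_0$. It satisfies $\Psi(\gamma)=\tau_\gamma\Psi(0)$. Since $S_{4\lambda^2}\Pi=\Pi$, equation (\ref{eqv}) gives
\[ v-\Psi(0)=(1-\cK W(0))^{-1}\cK\big(f(v)-f(v_j)-f'(v_j)(v-v_j)\big). \]
The last bracket is $\les(|v|+|v_j|)|v-v_j|^2$. By (\ref{holder}) and (\ref{interp}), its norm in $L^\infty Y'$ is $\les d_j^{17/16}$. If $j<J$, Lemma~\ref{bern} now gives
\[ \|v-v_{j+1}\|_\cY\les d_j^{17/16}+e^{-\sigma_j\mu_{j+1}/C_0}=d_j^{17/16}+d_j^2. \]
For $\mu_0$ large, this proves (\ref{claim}) for $j+1$.

We take $\Phi=\Phi_J$. We have $\sigma_J\geq\mu_J^{-1}\geq\eps^{1/2}$ and $\|v-v_J\|_\cZ\les d_J^{1/16}$. Also $\log(1/d_J)\gtrsim\eps^{-\alpha_0}$, with $\alpha_0=\log(33/32)/(2\log C_*)$. So $\alpha=\alpha_0/2$ works.
\end{proof}

\paraga We now fix
\[ a=\min(\alpha/2,\kappa/54),\quad m=\lceil\eps^{-2a}\rceil. \]
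We call \emph{negligible} a quantity which is $\les\eps^{-C}e^{-m/2}$ for some constant $C$. Its product with $T$ is $\les\eps^3$. By Proposition~\ref{gevrey}, and Lemma~\ref{bern} applied to $f\circ\Phi$,
\begin{equation}\label{tail}
\|Q_\mu f(v)\|_{L^\infty L^2}\text{ is negligible for }\eps^{-3/4}\leq\mu\leq\eps^{-1}.
\end{equation}

\begin{proposition}\label{high}
For $\eps^{-3/4}\leq\mu\leq\eps^{-1}$, we have $Q_\mu F=F'+F''$ with $\|F'\|_{X'}\les\mu^{-1}$ and $\|F''\|_{L^1L^2}\les\eps^3$. Moreover
\[ \|y\|_X\les\eps^{1+\kappa/3}. \]
\end{proposition}

\begin{proof}
With the notation of (\ref{eqw}), $F=F_1+\mathbf 1_{[0,T]}F_3+\mathbf 1_{[0,T]}f(v)$. Both $\beta_0$ and $\beta_1$ are now known to be bounded multiples of weights. So the estimates in the proof of Proposition~\ref{split} give $\|F_1\|_{X'}\les\eps$ and $\|\nabla F_3\|_{X'}\les1$. Together with (\ref{tail}), this proves the first statement.

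Next, $y=Qu^0+GQ_{1/(2\eps)}QF$, where we may equally write the last term as $GQ(Q_{1/(2\eps)}F)$. By (W3),
\[ \|Qu^0\|_X\les\eps^\kappa\|\Lambda Q\psi(0)\|_2\les\eps^{1+\kappa}. \]
We conclude by Proposition~\ref{linhigh} and the first statement with $\mu=1/(2\eps)$.
\end{proof}

\subsection{Averaging}\label{ss4}

To separate the slow motion from the periodic one, we differentiate using only samples taken at multiples of the period. Let
\[ \cD g=\frac1h\sum_{k=1}^mc_k(\tau_{kh}g-\tau_{-kh}g),\quad c_k=\frac{(-1)^{k+1}(m!)^2}{k\,(m-k)!\,(m+k)!}. \]
This is the central difference of order $2m$: it equals $\partial_t$ on polynomials of degree at most $2m$, and it vanishes on $h$-periodic functions. We have $|c_k|\leq1$ and $2\sum kc_k=1$. Comparing with the Taylor polynomial, we get
\begin{equation}\label{diff}
\|\cD g(0)-g'(0)\|\les mh^{-1}4^{-m}\sup_{|s|\leq2mh}\|g(s)\|
\end{equation}
for any holomorphic function $g$ on this disc, with values in a Banach space.

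The next proposition says that $\cD$ obeys the chain rule along $u$, up to an error which stays small after integration over the whole interval $[0,T]$.

\begin{proposition}[Averaging]\label{aver}
Under (\ref{H}),
\[ \Big|\int_0^T\!\!\int f(u)\,\cD u\,dx\,dt-\int\big([V](\psi(T))-[V](\psi(0))\big)dx\Big|\les m^4\eps^{\kappa/3}. \]
\end{proposition}

\begin{proof}
{\it First step.} We have
\[ \int_0^T\!\!\int\cD V(u)=\frac1h\sum_kc_k\Big(\int_{T-kh}^{T+kh}-\int_{-kh}^{kh}\Big)\int V(u)\,dx\,dt. \]
Each of these time intervals consists of $2k$ periods. By (\ref{near}) and $2\sum kc_k=1$, the right-hand side equals $\int([V](\psi(T))-[V](\psi(0)))$ up to $O(m^3\eps)$. It remains to bound the integral of $f(u)\cD u-\cD V(u)$.

For $v$ the chain rule is almost exact:
\begin{equation}\label{chain}
\|f(v)\cD v-\cD V(v)\|_{L^\infty L^1}\text{ and }\|f'(v)\cD v-\cD f(v)\|_{L^\infty L^2}\text{ are negligible.}
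\end{equation}
Indeed, by Proposition~\ref{gevrey} we may replace $v$ by $\Phi(0)$. Since $2mh<\eps^{1/2}$, we can then apply (\ref{diff}) to $\Phi(s,0)$, $V(\Phi(s,0))$ and $f(\Phi(s,0))$.

\medskip
{\it Second step.} We write $u_k=\tau_{kh}u$, and similarly for other functions. For $g=V$ or $g=f$, put
\[ \cR_g(z,z')=g'(z)(z'-z)-g(z')+g(z). \]
Then $|\cR_g(z,z')|\les|z'-z|^2$ and
\begin{equation}\label{defect}
g'(u)\cD u-\cD g(u)=\frac1h\sum_kc_k\big(\cR_g(u,u_k)-\cR_g(u,u_{-k})\big).
\end{equation}
The antisymmetric part of $\cR_V$ is of third order:
\[ \cT(z,d):=\cR_V(z,z+d)-\cR_V(z+d,z)=d^3\int_0^1s(1-s)f''(z+sd)\,ds. \]
It satisfies $|\partial_z^2\cT|\les|d|^3$, $|\partial_z\partial_d\cT|\les d^2$, and
\[ \partial_d\cT=f'(z+d)d-f(z+d)+f(z),\quad\partial_d^2\cT=f''(z+d)d. \]

Fix $1\leq k\leq m$, and put $r=w+y$, $A=v_k-v$ and $B=r_k-r$. We will show that the remainder
\[ \Omega=\cT(v+r,A+B)-\cT(v,A)-\partial_z\cT(v,A)r-\partial_d\cT(v,A)B \]
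satisfies
\begin{equation}\label{rem}
\|\Omega\|_{L^1L^1}\les k^3\eps^{2+\kappa/3}.
\end{equation}
Expand $\cT(u,A+B)$ in $B$, and then $\cT(u,A)$ and $\partial_d\cT(u,A)$ in $r$. As $A$ is bounded, $\partial_d\cT(u,A+sB)-\partial_d\cT(u,A)$ is $\les|B|$ for $0\leq s\leq1$. It is also $\les|B|(|A|+|B|)(|u|+|A|+|B|)$. Hence
\[ |\Omega|\les|A|\,|Ar|^2+|Ar|\,|AB|+\beta^2B^2,\quad\beta^2=\big((|A|+|B|)(|u|+|A|+|B|)\big)^\flat. \]

By Proposition~\ref{split}, (\ref{GN}) and (\ref{near}), at each time
\[ \|A\|_2+\|B\|_2+\|A\|_Z\les k\eps,\quad\|A\|_\infty\les k\eps^{1/2},\quad\|\beta\|_Z\les k^{1/2}\eps^{1/4}. \]
Both $|A|$ and $\beta$ are $\les u^\flat+u_k^\flat+|v|+|v_k|$, which is a bounded multiple of a weight. We estimate $w$ in $L^2Y$, using $\|w_k-w\|_{L^2Y}\les k\eps$, and we estimate $y$ in $X$. This gives
\[ \|Ar\|_{2,2}\les k\eps,\quad\|AB\|_{2,2}\les k^2\eps^2+\eps^{1+\kappa/3},\quad\|\beta B\|_{2,2}\les k^{3/2}\eps^{5/4}+\eps^{1+\kappa/3}, \]
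and (\ref{rem}) follows.

\medskip
{\it Third step.} We write $\simeq$ between two functions whose integrals on $[0,T]\times\R^3$ differ by $O(k^3h\eps^{\kappa/3})$. A function which is $\les k^2\eps$ in $L^\infty L^1$ is $\simeq$ to its shift by $kh$. This applies to $\cR_V(u_k,u)$, $\cR_V(v_k,v)$ and $r_k\cR_f(v_k,v)$. Using also (\ref{rem}), we obtain
\begin{align*}
\cR_V(u,u_k)-\cR_V(u,u_{-k})&\simeq\cT(u,A+B)\\
&\simeq\cT(v,A)+\partial_z\cT(v,A)r+\partial_d\cT(v,A)B\\
&=\cR_V(v,v_k)-\cR_V(v_k,v)+r\cR_f(v,v_k)-r_k\cR_f(v_k,v)\\
&\simeq\cR_V(v,v_k)-\cR_V(v,v_{-k})+r\big(\cR_f(v,v_k)-\cR_f(v,v_{-k})\big).
\end{align*}
Multiply by $c_k/h$, sum over $k$, and use (\ref{defect}) for $u$ and for $v$. Up to $O(m^4\eps^{\kappa/3})$, the integral of $f(u)\cD u-\cD V(u)$ equals that of
\[ \big(f(v)\cD v-\cD V(v)\big)+r\big(f'(v)\cD v-\cD f(v)\big). \]
By (\ref{chain}) and $\|r\|_{L^\infty L^2}\les1$, this last integral is $\les\eps^3$.
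\end{proof}

\section{Proof of Theorems~\ref{th1} and~\ref{th2}}\label{s4}

\paraga Proposition~\ref{aver} will show that a modified energy, which agrees with $E$ at low frequencies, is almost conserved. We must also check that nothing is exchanged with the high frequencies, and the first two steps below do this. For a function $p(\xi)$, we write
\[ \langle p\rangle=\int p(\xi)\big(|\hat\psi(T,\xi)|^2-|\hat\psi(0,\xi)|^2\big)d\xi, \]
where the Fourier transform is unitary.

\begin{proof}[Proof of Theorem~\ref{th1}]
By density and time reversal, we may assume that $\psi(0)\in H^2$ and $t\geq0$. Suppose that (\ref{H}) holds, and put $\mu=(m\eps)^{-1}$.

\bigskip
{\it First step.} We claim that if $p$ is supported in $|\xi|\geq2\mu$ and $|p|\les m\eps^{-2}\Lambda$, then
\begin{equation}\label{step1}
|\langle p\rangle|\les m^{-2}+m^7\eps^\kappa.
\end{equation}
Write $Q_\mu=Q_{\mu/2}Q_\mu$ in Duhamel's formula. By (\ref{dual}) and Proposition~\ref{high},
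\[ \|Q_\mu(\psi(T)-U(T)\psi(0))\|_2\les\mu^{-1-\kappa}. \]
As $\|Q_\mu\psi\|_2\les\mu^{-1}$, it follows that
\[ \int_{|\xi|\geq2\mu}\big||\hat\psi(T)|^2-|\hat\psi(0)|^2\big|\,d\xi\les\mu^{-2-\kappa}\leq m^3\eps^{2+\kappa}. \]
For $|\xi|\leq m^3/\eps$ we have $|p|\les m^4\eps^{-2}$, and we use this estimate. For $|\xi|\geq m^3/\eps$ we have $|p|\les m^{-2}|\xi|^2$, and we use the bound on $\psi$ in $H^1$. This proves (\ref{step1}).

\bigskip
{\it Second step.} Let $p_\infty=\eps^{-2}\Lambda^2(1-\chi(\eps|\xi|))$. We claim that
\begin{equation}\label{step2}
|\langle p_\infty\rangle|\les\eps^{\kappa/3}.
\end{equation}
All double integrals in this step are over $[0,T]\times\R^3$. The energy identity gives $\frac12\langle p_\infty\rangle=\iint f(u)\partial_ty$. We split
\[ f(u)=\big(f(u)-f(\bar u)\big)+\big(f(\bar u)-f(v)\big)+f(v). \]
The last term contributes $\iint Qf(v)\,\partial_tu$, which is $\les\eps^3$ by (\ref{tail}).

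For the first term, we use
\[ (f(u)-f(\bar u))\partial_ty=\partial_t\big(V(u)-V(\bar u)-f(\bar u)y\big)-\big(f(u)-f(\bar u)-f'(\bar u)y\big)\partial_t\bar u. \]
The boundary terms are $\les\|y\|_{L^\infty L^2}^2\les\eps^2$. By Propositions~\ref{split} and~\ref{high}, the rest is
\[ \les\eps^{-2}\iint\beta_0y^2(|\dot v|+|\dot w|)\les\eps^{-2}\|y\|_X\big(\|y\|_X+\|y\|_{L^\infty L^2}\|\dot w\|_{L^2L^\infty}\big)\les\eps^{\kappa/3}. \]

For the middle term, we integrate by parts in time. The boundary terms are $\les\eps$, and there remains $-\eps^{-2}\iint\Theta y$, where
\[ \Theta=\eps^2\partial_t\big(f(\bar u)-f(v)\big)=f'(\bar u)\dot w+\big(f'(\bar u)-f'(v)\big)\dot v. \]
The function $\beta=\bar u^\flat+v^\flat+|\dot v|$ is a bounded multiple of a weight, and
\[ |\nabla\Theta|\les\beta\Big(\beta\big(|\nabla w|+|\nabla\dot w|\big)+\big(|w|+|\dot w|\big)\big(|\nabla\bar u|+|\nabla v|+|\nabla\dot v|\big)\Big). \]
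By Proposition~\ref{split}, the large bracket is $\les1$ in $L^2L^2$, so $\|\nabla\Theta\|_{X'}\les1$. Since $y=Q_{1/(2\eps)}y$,
\[ \eps^{-2}\Big|\iint\Theta y\Big|\leq\eps^{-2}\|Q_{1/(2\eps)}\Theta\|_{X'}\|y\|_X\les\eps^{\kappa/3}. \]
This proves (\ref{step2}).

\bigskip
{\it Third step.} For $s\in\R$, the symplectic product of $u$ and $\tau_su$ satisfies
\[ \frac d{dt}\int(\dot u\,\tau_su-u\,\tau_s\dot u)\,dx=\int(F\,\tau_su-u\,\tau_sF)\,dx. \]
For large $|t|$, $u$ is a free wave and this product equals $\int\Lambda\sin(s\omega)|\hat\psi|^2d\xi$. Integrating over $t\in\R$, we find
\[ \langle\Lambda\sin(s\omega)\rangle=\int_0^T\!\!\int f(u)(\tau_su-\tau_{-s}u). \]
Let $p_0=h^{-1}\Lambda\sum_kc_k\sin(kh\omega)$. Then $\langle p_0\rangle=\int_0^T\!\int f(u)\cD u$, and Proposition~\ref{aver} gives
\begin{equation}\label{step3}
E(\psi(T))-E(\psi(0))=\big\langle\tfrac14|\xi|^2-p_0\big\rangle+O(m^4\eps^{\kappa/3}).
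\end{equation}

For $|\xi|\leq2\mu$, the number $\nu=\omega-\eps^{-2}$ satisfies $mh\nu\les1$, and $\sin(kh\omega)=\sin(kh\nu)$. We apply (\ref{diff}) to $s\mapsto e^{is\nu}$. Up to a negligible error,
\[ p_0=\tfrac12\Lambda\nu=\frac{\Lambda|\xi|^2}{2(\Lambda+1)}=\tfrac14|\xi|^2\big(1+O(m^{-2})\big). \]
So these frequencies contribute $O(m^{-2})$ to (\ref{step3}). For $|\xi|\geq2\mu$, we have
\[ \big|\tfrac14|\xi|^2-p_0-\tfrac14p_\infty\big|\les m\eps^{-2}\Lambda, \]
and we use (\ref{step1}) and (\ref{step2}). Since $\kappa/3\geq18a$,
\[ |E(\psi(T))-E(\psi(0))|\les m^{-2}+m^7\eps^{\kappa/3}\les\eps^{4a}. \]
Conservation of the energy (\ref{energy}) gives $|N(\psi(T))-N(\psi(0))|\les\eps^2$.

\bigskip
{\it Conclusion.} The two quantities in (\ref{H}) depend continuously on $T$, and (\ref{H}) holds for small $T$. Suppose that it holds for some $T\leq\exp(\eps^{-a})$. The last two estimates, at all times up to $T$, give $\|\psi(t)\|_{H^1}\leq M/2$ on $[0,T]$. Proposition~\ref{high} gives $\|\beta_0y\|_{L^2([0,T]\times\R^3)}\leq\eps/2$. Hence (\ref{H}) holds up to $T=\exp(\eps^{-a})$, and the theorem follows with $b=4a$.
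\end{proof}

\paraga It remains to deduce the confinement from the two adiabatic invariants. This is the argument of Cazenave and Lions (\cite{CL82}), which we include for completeness.

\begin{proof}[Proof of Theorem~\ref{th2}]
We have $|[V](z)|\les|z|^{10/3}$. Summing the Gagliardo--Nirenberg inequality over unit cubes gives
\begin{equation}\label{conc}
-E(\phi)\leq\int[V](\phi)\,dx\les\|\phi\|_{H^1}^2\sup_{x_0}\|\phi\|_{L^2(|x-x_0|\leq1)}^{4/3}.
\end{equation}
Together with Theorem~\ref{th1}, this proves (i).

For (ii), it is enough by Theorem~\ref{th1} to prove the following: a sequence $\phi_j$ with $N(\phi_j)\to n$ and $E(\phi_j)\to\mathcal E(n)<0$ has a subsequence which converges in $H^1$ after translations.

Such a sequence is bounded in $H^1$. By (\ref{conc}), after translations and extraction it converges weakly and almost everywhere to some $\phi\neq0$. If $0<N(g)\leq n$, dilating $g$ to mass $n$ shows that
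\[ E(g)\geq N(g)\,\mathcal E(n)/n, \]
with strict inequality when $N(g)<n$. By the Brezis--Lieb lemma, $N$ and $E$ are asymptotically additive on $\phi$ and $\phi_j-\phi$. Hence
\[ \mathcal E(n)\geq E(\phi)+\big(1-N(\phi)/n\big)\mathcal E(n). \]
This forces $N(\phi)=n$ and $E(\phi)=\mathcal E(n)$. So $\phi_j\to\phi$ in $L^2$. The potential terms then converge, hence so do the norms $\|\nabla\phi_j\|_2$, and $\phi_j\to\phi$ in $H^1$.
\end{proof}

\end{document}
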